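# Non-self-dual Yang–Mills connections of every charge on the four-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every SU(2)-bundle over the round $S^4$ carries Yang–Mills connections of arbitrarily large energy that are neither self-dual nor anti-self-dual. This settles the case $c_2=\pm1$, left open by Sibner–Sibner–Uhlenbeck and Sadun–Segert. The proof transfers to gauge theory the doubling construction of Medina and Musso for the Yamabe equation.

## 1. Introduction

Identify $\mathfrak{su}(2)$ with Euclidean $(\mathbb R^3,\times)$. An SU(2)-connection on $S^4$ is then the same as a metric connection $A$ on an oriented rank three bundle $E$. Its energy and charge are
$$\mathcal E(A)=\frac1{16\pi^2}\int|F_A|^2,\qquad \kappa=\frac1{16\pi^2}\int\langle F_A\wedge F_A\rangle\in\mathbb Z .$$
Up to a sign convention, $\kappa$ is the second Chern number. The Yang–Mills equation is $J_A:=d_A^*F_A=0$. We have $\mathcal E\ge|\kappa|$, with equality exactly for *instantons*, the self-dual and anti-self-dual connections. The question is which bundles carry other solutions.

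**Previous results.**

- Bourguignon and Lawson [BL] proved that weakly stable solutions are instantons.
- Sibner, Sibner and Uhlenbeck [SSU] constructed infinitely many other solutions with $\kappa=0$.
- Sadun and Segert [SS] constructed non-instanton solutions for every $\kappa\ne\pm1$, using the symmetry reduction of Bor and Montgomery [BM]; see also Bor [B]. Their construction gives finitely many solutions for each $\kappa\neq0$.
- The case $\kappa=\pm1$ has, to my knowledge, remained open. It is also the case in which the numerical search of Radu and Tchrakian [RT] met difficulties.
- Recent progress concerns non-existence. Solutions with $\mathcal E<|\kappa|+2$ are instantons (Gursky–Kelleher–Streets [GKS]). Waldron and Yin [WY] improved the bound to $|\kappa|+2+\epsilon_\kappa$ by finding obstructions to gluing instantons to anti-instantons at bounded energy.

**Theorem.** *There is a constant $C_0$ with the following property. For every $\kappa\in\mathbb Z$ and every $\Lambda\ge C_0(1+|\kappa|)$, the SU(2)-bundle of charge $\kappa$ over the round $S^4$ carries a smooth irreducible Yang–Mills connection $B$, neither self-dual nor anti-self-dual, with*
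$$\Lambda\le\mathcal E(B)\le\Lambda+C_0 .$$

Existence is new for $\kappa=\pm1$. For every $\kappa\ne0$, I am not aware of an earlier proof that there are infinitely many critical values.

**Method.** Medina and Musso [MM], building on [dPMPP], solve a conformally invariant equation with no small parameter by placing $k\gg1$ bubbles on each of two circles that double the equator. The separation of the circles is fixed by a lower order balance. This balance can be computed because the leading part of the error is symmetric and exerts no force.

We follow that scheme. A circle of bubbles is replaced by a monopole with charge of order $k$, concentrated along a fibre of the Hopf map $\mathbb R^4\to\mathbb R^3$. The fibres lie over two nearby interlaced $N$-gons, which double the equator, and over three points on the axis. The leading part of the error is absorbed into the monopole masses, and the remaining force is the gradient of an explicit function. Symmetry under a cyclic group of order $k$ permits two different masses, close to $m$ and $k-m$. This lets the large charges cancel to any prescribed integer.

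Several other ideas are borrowed. The building block is the hyperbolic monopole [A]. The two masses correspond to the two constituents of a caloron [KvB, LL], which Foscolo and Ross [FR] glued into an abelian background in the anti-self-dual case, in the spirit of [JT]. That only monopoles of opposite duality exert forces on each other goes back to Manton [M]. Balancing by fluxes is familiar from minimal surfaces [K]. Wang [Wa] glued instantons and anti-instantons along closed geodesics on other four-manifolds.

Apart from standard analysis, the only result we quote is the dimension of the deformation space of the charge one monopole (Lemma 5.2).

## 2. A balanced configuration

Consider the following $2N+3$ points $p_i\in\mathbb R^3=\mathbb C\times\mathbb R$, each carrying two signs. Here $\rho=\sqrt{1-h^2}$, $j\in\mathbb Z/N$, and $s,c,b>0$.

| point | $\varepsilon_i$ | $q_i$ |
|---|---|---|
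| $(\rho e^{2\pi \mathrm i j/N},\,h)$ | $-$ | $-$ |
| $((\rho+\xi)e^{\pi \mathrm i(2j+1)/N},\,h+\eta)$ | $+$ | $+$ |
| $p_1=-s\,e_3$ | $+$ | $+$ |
| $p_2=c\,e_3$ | $-$ | $+$ |
| $p_3=c(1+b)\,e_3$ | $+$ | $-$ |

The configuration depends on $\mathbf p=(\xi,\eta,h,s,c,b)\in\mathbb R^6$. Put
$$W(\mathbf p)=\sum_{\varepsilon_i=+,\ \varepsilon_j=-}q_iq_j\frac{|p_j|}{|p_i-p_j|}.$$

**Lemma 2.1.** *For large $N$ there is a closed ellipsoid $\mathcal U\subset\mathbb R^6$ on which the points are distinct and $s,c,b>0$, such that $\nabla W\neq0$ on $\partial\mathcal U$ and $\deg(\nabla W,\mathcal U,0)\ne0$.*

*Proof.* Let $\rho'=\rho+\xi$, $c'=c(1+b)$, $w=(\xi^2+\eta^2)/(\rho\rho')$ and
$$S(w)=\sum_{l=1}^N\Big(w+4\sin^2\frac{(2l-1)\pi}{2N}\Big)^{-1/2}.$$
Then $U:=-W$ equals
$$\frac{N S(w)}{\sqrt{\rho\rho'}}+\frac N{\sqrt{1+2sh+s^2}}-\frac N{\sqrt{1-2c'h+c'^2}}-\frac{Nc}{\sqrt{\rho'^2+(c-h-\eta)^2}}-\frac c{c+s}+\frac1b .$$
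We have $S_0:=S(0)\asymp N\log N$ and $S_1:=-S'(0)\asymp N^3$. Substitute
$$(\xi,\eta)=N^{-3/2}(\hat\xi,\hat\eta),\qquad (h,s)=N^{-1}(\hat h,\hat s),\qquad b=N^{-1/2}\hat b,$$
and let the new variables and $c$ range over a compact set with $\hat s,c,\hat b>0$. Then $w=O(N^{-3})$, so $S(w)/S_0\to1$ and $S'(w)/S_1\to-1$. Differentiating $U$ gives, uniformly as $N\to\infty$,
$$\frac{N^{1/2}}{S_1}U_\xi\to-2\hat\xi,\qquad \frac{N^{1/2}}{S_1}U_\eta\to-2\hat\eta,\qquad \frac{U_h}{S_0}\to\hat h,$$
$$\frac{U_c}N\to\frac{c-1}{(1+c^2)^{3/2}},\qquad U_s\to\frac1c-\hat h-\hat s,\qquad \frac{U_b}N\to\frac{c^2}{(1+c^2)^{3/2}}-\frac1{\hat b^2}.$$
Indeed, the discarded terms are $O(N^2\log N)$ in $U_\xi$ and $U_\eta$, and $O(N)+o(S_0)$ in $U_h$. The last three derivatives do not involve $S$.

The limit map vanishes at $\hat\xi=\hat\eta=\hat h=0$, $c=\hat s=1$, $\hat b=2^{3/4}$. Its Jacobian there is triangular and invertible. Take a small ball about this point in the rescaled variables and use homotopy invariance of the degree. ∎

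Fix such an $N\ge5$ and $\mathcal U$. From now on $\mathbf p\in\mathcal U$, and $m,k$ are integers with
$$k\ \text{large},\qquad \tfrac37k\le m\le\tfrac47k,\qquad m\equiv2\pmod N.\tag{2.1}$$
Constants $C$ and $O(\cdot)$ terms are uniform in $\mathbf p,m,k$. Fix a smooth function $0\le\chi\le1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

## 3. Building blocks

### The hyperbolic monopole

On $S^4=\mathbb C^2\cup\{\infty\}$ define $r$, $\theta$ and $n\in S^2$ by
$$\frac{2z_1}{1+|z|^2}=e^{\mathrm i\theta}\operatorname{sech}r,\qquad \frac{(2z_2,\,1-|z|^2)}{1+|z|^2}=n\tanh r .$$
Then $\{r=0\}$ is the unit circle in the $z_1$-plane. The round metric is conformal to the metric $dr^2+\sinh^2r\,g_{S^2}+d\theta^2$ of $H^3\times S^1$. Let $\psi=\arg z_2$ be the azimuth of $n$, and let $\omega=-dn_3\wedge d\psi$ be the area form. Orient $S^4$ by $d\theta\wedge dr\wedge\omega$.

For a function $K(r)$ and a real 1-form $\gamma$, consider the connection $(K-1)\,n\times dn+n\gamma$ on the trivial $\mathbb R^3$-bundle. It satisfies $\nabla n=K\,dn$ and
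$$F=dK\wedge(n\times dn)+K\,dn\wedge\gamma+n\big(d\gamma+(K^2-1)\omega\big),$$
$$\langle F\wedge F\rangle=d\big[\gamma\wedge d\gamma+2(K^2-1)\gamma\wedge\omega\big].\tag{3.1}$$
For $\gamma=H(r)d\theta$, self-duality means $H'=(1-K^2)/\sinh^2r$ and $K'=-HK$. For real $\lambda>1$ these equations are solved by
$$K_\lambda=\frac{\lambda\sinh r}{\sinh\lambda r},\qquad H_\lambda=\lambda\coth\lambda r-\coth r .$$
The resulting connection $A_\lambda$ is smooth across $r=0$. Its curvature is a sum of three terms of the form
$$(\text{Kähler form of an orthogonal complex structure})\otimes(\text{unit vector}),$$
with coefficients $H'$, $HK/\sinh r$ and $HK/\sinh r$. In particular $|F_{A_\lambda}|\le C(r+\lambda^{-1})^{-2}$ for bounded $r$.

Dropping the exponentially small terms gives the reducible connection
$$A^0_\lambda=-n\times dn+(\lambda-\coth r)\,n\,d\theta .$$
Regard $n^\perp$ as a complex line bundle, with $\mathrm i=n\times$. On it $A^0_\lambda$ has curvature $\mathrm i\Omega$, where
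$$\Omega=\frac{dr\wedge d\theta}{\sinh^2r}-\omega$$
is closed and self-dual. For $\lambda=1$ this line bundle and its connection are smooth on all of $S^4\setminus\{r=0\}$, because $(1-\coth r)d\theta$ is smooth there.

### Hopf fibres

Let $x=\pi(z)=(2\bar z_1z_2,|z_1|^2-|z_2|^2)$ be the Hopf map, let $X$ generate $z\mapsto e^{\mathrm it}z$, and let $C_i=\pi^{-1}(p_i)$.

Choose $T_i\in\mathbb R_+\cdot U(2)$ taking $C_i$ to $\{r=0\}$. Follow it by conjugation of both coordinates if $q_i=-1$, and then by conjugation of the second coordinate if $\varepsilon_i=-1$. Pull back $r,n,\theta,\psi,\Omega$ by this conformal map. We add the index $i$ to these objects when needed. Changing $T_i$ only adds constants to $\theta$ and $\psi$. We have $*\Omega_i=\varepsilon_i\Omega_i$ and
$$X=q_i(\partial_\theta+\varepsilon_i\partial_\psi),\qquad \coth r=\frac{|p_i|+|x|}{|x-p_i|},\qquad n_3=\frac{|p_i|-|x|}{|x-p_i|}.$$
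Therefore
$$\iota_X\Omega_i=2q_i\,du_i,\qquad u_i:=\frac{\coth r-\varepsilon_in_3}2=\begin{cases}|x|/|x-p_i|,&\varepsilon_i=+,\\ |p_i|/|x-p_i|,&\varepsilon_i=-.\end{cases}\tag{3.2}$$
If $\varepsilon_i=+$ and $\varepsilon_j=-$, then $u_j(p_i)=u_i(p_j)=|p_j|/|p_i-p_j|$. So for a variation $\dot{\mathbf p}$ that moves $p_i$ with velocity $\dot p_i$,
$$dW(\dot{\mathbf p})=\sum_i q_i\sum_{j:\,\varepsilon_j=-\varepsilon_i}q_j\,du_j(\dot p_i).\tag{3.3}$$

Fix $r_0>0$ so that the tubes $U_i=\{r_i\le4r_0\}$ are disjoint for all $\mathbf p\in\mathcal U$. Let $\varrho$ be the round distance to $\bigcup C_i$.

## 4. The approximate solution

### The abelian background and its symmetries

The set $S^*=S^4\setminus\bigcup C_i$ is simply connected. On it let $L=\bigotimes_i n_i^\perp$, each factor carrying the connection $A^0_1$. The curvature of $L$ is $\mathrm i\mathcal F$, where $\mathcal F=\sum\Omega_i$. Let $A^0$ be the induced connection on $E^0=\mathbb R\oplus L$. It is Yang–Mills, since $\mathcal F$ is closed and coclosed.

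Let $\sigma(z)=\bar z$, and put
$$\hat\Gamma=\{\operatorname{diag}(t_1,t_2)\in U(2):(t_2/t_1)^N=1\},\qquad \hat G=\hat\Gamma\rtimes\langle\sigma\rangle .$$
The group $\hat G$ covers the dihedral symmetry group of the configuration. The form $\mathcal F$ is preserved by $\hat\Gamma$ and reversed by $\sigma$. Since $S^*$ is simply connected, each element lifts to a connection-preserving map of $L$, which is linear on $\hat\Gamma$ and antilinear otherwise. The lift is determined by its action on the fibre $L_0\cong\mathbb C$ over the origin, and that action can be prescribed. Let $\sigma$ act on $L_0$ by conjugation, and let $(t_1,t_2)$ act by
$$t_1^{\ell+1}t_2^{-1},\qquad \ell=m+2N-2\equiv0\pmod N .$$
Letting $\sigma$ act by $-1$ on $\mathbb R$, we obtain an action of $\hat G$ on $(E^0,A^0)$.

We recall the moment map $\Phi$ of a circle action on a line bundle with invariant connection of curvature $\mathrm i\mathcal F$. It is defined by $\mathrm{Lie}_X=\nabla_X-\mathrm i\Phi$. It equals $\alpha(X)$ if $\nabla=d+\mathrm i\alpha$ in an invariant frame, it satisfies $d\Phi=-\iota_X\mathcal F$, and at a fixed point it is the weight of the action. By (3.2) and $\sum q_iu_i(0)=1-N$, the moment map of the Hopf action on $L$ is
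$$\Phi=m-2\sum_i q_iu_i.\tag{4.1}$$

An element of $\hat G$ taking $C_i$ to $C_j$ preserves $r$ and $n_3$, and acts by $(\theta,\psi)\mapsto\pm(\theta,\psi)+\text{const}$. It thus acts on $n$ by some $O\in O(3)$. We lift it to the trivial $\mathbb R^3$-bundles over the tubes by $(\det O)\,O$. This defines an action that preserves $A_\lambda$ and $A^0_\lambda$.

### Matching

On $U_i$ write $\mathcal F-\Omega_i=d\beta_i$, where $\beta_i$ is given by the radial homotopy formula. The form $\beta_i$ is smooth, vanishes along $C_i$, and does not depend on $m,k$. The collection of forms $n\beta_i$ is $\hat G$-invariant. Define $\lambda_i$ by
$$m-2\sum_{j\ne i}q_ju_j(p_i)-q_i\lambda_i=\nu_i:=\begin{cases}0,&q_i=+,\\k,&q_i=-.\end{cases}\tag{4.2}$$
Thus $\lambda_i$ equals $m$ or $k-m$, respectively, plus a function of $\mathbf p$ alone.

Let $P_i$ be the set of unitary connection-preserving isomorphisms
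$$(n^\perp,\ A^0_{\lambda_i}+n\beta_i)\to L\quad\text{over }U_i\setminus C_i.$$
The group $\hat G$ acts on $\bigsqcup P_i$. Define
$$\Gamma=\{(t_1,t_2)\in\hat\Gamma:\ t_1^k(t_2/t_1)^2=1\},\qquad G=\Gamma\rtimes\langle\sigma\rangle .$$
The group $G$ has order $2Nk$. It maps onto the dihedral group, and the kernel is the subgroup $\mathbb Z_k$ of the Hopf circle.

**Lemma 4.1.** *There is a $G$-invariant choice of elements $f_i\in P_i$.*

*Proof.* The two line bundles have the same curvature, so $\operatorname{Hom}(n^\perp,L)$ is flat and its moment map is constant. In the spherical coordinate frame, $n^\perp$ has connection form $n_3d\psi+(\lambda_i-\coth r)d\theta+\beta_i$. Its moment map is therefore $q_i(\lambda_i-2u_i)+\beta_i(X)$. Letting $r\to0$ and using (4.1) and (4.2), we find that the constant is $\nu_i$.

Since $\nu_i$ is an integer, the holonomy along Hopf orbits is trivial. These orbits generate $\pi_1(U_i\setminus C_i)$. Hence $P_i$ is a circle, and $e^{\mathrm it}$ acts on it by $e^{\mathrm i\nu_it}$. In particular $\mathbb Z_k$ acts trivially on every $P_i$.

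We next show that $\Gamma$ acts trivially on $P_1,P_2,P_3$. Let $\zeta=e^{2\pi \mathrm i/N}$. The element $(1,\zeta)$ fixes the plane $z_2=0$, which contains $C_2$ and $C_3$. Along this plane it acts on $L$ by a locally constant scalar, equal to $\zeta^{-1}$ near the origin. For $i=2,3$ we have $q_i\varepsilon_i=-1$. So it acts on $n_i^\perp$ by $\zeta^{-1}$ inside $C_i$, where $n=e_3$, and by $\zeta$ outside. Consequently it acts trivially on $P_2$, by $\zeta$ on $L$ between $C_2$ and $C_3$, and by $\zeta^2$ on $P_3$.

Similarly $(\zeta,1)$ fixes the plane $z_1=0$, which contains $C_1$. Inside $C_1$ it acts on $L$ by $\zeta^{\ell+1}=\zeta$ and on $n_1^\perp$ by $\zeta$. So it acts trivially on $P_1$.

Either of these two elements generates $\hat\Gamma$ together with the Hopf circle. Thus $\hat\Gamma$ acts trivially on $P_1$ and $P_2$, and by $t_1^k(t_2/t_1)^2$ on $P_3$. This proves the assertion about $\Gamma$.

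Every $p_i$ lies on a mirror of the dihedral group. So the stabiliser of $C_i$ in $G$ is generated by a subgroup acting trivially on $P_i$, namely $\mathbb Z_k$ or $\Gamma$, and one antilinear involution. The involution acts on the circle $P_i$ by a reflection, which has two fixed points. Choose a fixed point for one circle in each $G$-orbit and transport it by $G$. ∎

Use the $f_i$ to glue $U_i\times\mathbb R^3$, which is $\mathbb Rn\oplus n^\perp$ off $C_i$, to $E^0$. This gives a $G$-equivariant bundle $E\to S^4$. We also write $n$ for the unit section of $\mathbb R\subset E^0$.

Define $A=A^0$ outside the tubes. On $U_i$, with $\lambda=\lambda_i$, put
$$A=\chi(r/r_0)A_\lambda+\big(1-\chi(r/r_0)\big)A^0_\lambda+\big(1-\chi(\lambda r)\big)\,n\beta_i .$$
This connection is smooth and $G$-invariant, and it equals $A^0$ for $r\ge2r_0$.

The invariant choices of $(f_i)$ form a finite covering of $\mathcal U$, so we may choose them smoothly in $\mathbf p$. Since $\mathcal U$ is contractible, the bundles $E$ can be identified equivariantly with a fixed bundle, on which $A$ depends smoothly on $\mathbf p$.

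**Lemma 4.2.** *Let $\delta=k^{-5/8}$. Then*
$$|F_A|\le C(\varrho+k^{-1})^{-2},\qquad |A-A^0|\le C/\varrho,\qquad \|J_A\|_{L^{4/3}}\le C\delta.\tag{4.3}$$
*Moreover there is an integer $\kappa_0$, independent of $\mathbf p,m,k$, such that*
$$\kappa(E)=(2N-1)m-(N-1)k+\kappa_0,\qquad \mathcal E(A)=m+(N+1)k+O(1).\tag{4.4}$$

*Proof.* On $r\le r_0$ we have $A=A_\lambda+e$, with $e=(1-\chi(\lambda r))n\beta_i$. Since $\beta_i=O(r)$ and $|\nabla_{A_\lambda}^jn|\le Cr^{-j}$, we get $|\nabla_{A_\lambda}^je|\le Cr^{1-j}$ for $j\le2$. Hence $|F_A-F_{A_\lambda}|\le C$. As $A_\lambda$ is Yang–Mills,
$$|J_A|\le C\big(|\nabla^2e|+|F_{A_\lambda}||e|+|e||\nabla e|+|e|^3\big)\le C/r .$$
On $r\ge k^{-1/2}$, the form $A-A^0$ and its first two derivatives are $O(k^Ce^{-\sqrt k/3})$, and therefore so is $J_A$. The third bound in (4.3) follows, because
$$\Big(\int_0^{k^{-1/2}}r^{-4/3}r^2dr\Big)^{3/4}\le Ck^{-5/8}.$$
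The first two bounds follow from these estimates and the explicit formulas.

By (3.1), the tube $U_i$ contributes $\int_{\partial U_i}\gamma\wedge(d\gamma-2\omega)$ to $16\pi^2\kappa$, where $\gamma=(\lambda_i-\coth r)d\theta+\beta_i$. The boundary is oriented by $-\varepsilon_i\,d\theta\wedge\omega$. So this contribution is $16\pi^2\varepsilon_i\lambda_i$ plus a function of $\mathbf p$. The exterior contribution depends only on $\mathbf p$. From the table,
$$\kappa(E)=Nm-(N-1)(k-m)+\kappa_0(\mathbf p).$$
The function $\kappa_0$ is continuous and integer-valued, hence constant.

Again by (3.1),
$$\int_{r\le r_0}|F_{A_\lambda}|^2=16\pi^2(1-K_\lambda^2)H_\lambda\big|_{r_0}=16\pi^2\lambda+O(1).$$
Since $F_{A_\lambda}$ is bounded in $L^1$ on the tube, $\mathcal E(A)=\sum\lambda_i+O(1)=(N+2)m+(N+1)(k-m)+O(1)$. ∎

In particular $\|F_A\|_{L^{4/3}}\le C$ and $\|F_A\|_{L^2}\le Ck^{1/2}$.

## 5. Linear theory

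We use the round metric and write $(\cdot,\cdot)$ for the $L^2$ product. Let $\mathcal H$ be the space of $G$-invariant $E$-valued 1-forms of class $H^1$, with norm
$$\|a\|^2=\|\nabla_Aa\|_{L^2}^2+3\|a\|_{L^2}^2 .$$
The inequalities of Kato, Sobolev and Hardy (the last in codimension three) give
$$\|a\|_{L^4}+\|a/\varrho\|_{L^2}\le C\|a\|.\tag{5.1}$$
By the Weitzenböck formula, the gauge-fixed Hessian
$$\mathcal L(a,b)=(d_Aa,d_Ab)+(d_A^*a,d_A^*b)+(F_A,[a\wedge b])$$
satisfies
$$\mathcal L(a,a)=\|a\|^2+2(F_A,[a\wedge a]).\tag{5.2}$$

### The effect of the symmetry

Let $a^\perp$ denote the $L$-component of $a$ on $S^*$.

**Lemma 5.1.** *There is a constant $R_0$ such that, for $a\in\mathcal H$ and for $G$-invariant $H^1$ sections $\varphi$ of $E$,*
$$k\|a^\perp\|_{L^2(\varrho\ge R_0/k)}\le C\|a\|,\qquad \|\varphi\|_{L^4}\le C\|d_A\varphi\|_{L^2}.$$

*Proof.* By (4.1), $|\Phi-m|\le C/\varrho$. So for large $R_0$ we have $\operatorname{dist}(\Phi,k\mathbb Z)\ge2k/7$ on $\{\varrho\ge R_0/k\}$. A $\mathbb Z_k$-invariant $L$-valued form $w$ has only Hopf weights in $k\mathbb Z$, and $\Phi$ is constant on orbits. Hence, on any Hopf-invariant subset of this region,
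$$\tfrac27k\|w\|_{L^2}\le\|(\mathrm{Lie}_X+\mathrm i\Phi)w\|_{L^2}\le C\big(\|\nabla_{A^0}w\|_{L^2}+\|w\|_{L^2}\big).$$
The last term is absorbed for large $k$. By (4.3) and (5.1), $\|\nabla_{A^0}a\|_{L^2}\le C\|a\|$. This proves the first inequality.

For the second, take a fixed ball $D_0$ about the origin that misses the tubes, and write $\varphi=fn+w$ there. The function $f$ is odd under $\sigma$, so it has mean zero. Poincaré's inequality for $f$ and the estimate above for $w$ give $\|\varphi\|_{L^2(D_0)}\le C\|d_A\varphi\|_{L^2}$. Finally,
$$\|\varphi\|_{L^4}\le C\big(\|d|\varphi|\|_{L^2}+\|\varphi\|_{L^2(D_0)}\big)\le C\|d_A\varphi\|_{L^2}.\qquad∎$$

### The limit operator

In the coordinates $y=\lambda_i r n\in\mathbb R^3$ and $t=\lambda_i\theta$, the connection $A$ converges smoothly on compact sets as $k\to\infty$. The limit is the Prasad–Sommerfield monopole
$$A_\infty=(K-1)\,n\times dn+Hn\,dt,\qquad K=\frac{|y|}{\sinh|y|},\quad H=\coth|y|-\frac1{|y|}.$$
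Consider it on $M_\tau=\mathbb R^3\times\mathbb R/\tau\mathbb Z$, oriented so that its curvature $F_\infty$ is self-dual.

Let $\mathcal H_\infty$ consist of the 1-forms $a$ with $\nabla_{A_\infty} a\in L^2$ and $a/(1+|y|)\in L^2$. Compactly supported forms are dense in it. Put $D=(d_{A_\infty}^*,\sqrt2\,d_{A_\infty}^-)$. Self-duality implies that the gauge-fixed Hessian of $A_\infty$ is
$$\|Da\|_{L^2}^2=\|\nabla a\|_{L^2}^2+2(F_\infty,[a\wedge a]).\tag{5.3}$$
For $v\in\mathbb R^4$ let $Z_v=\iota_vF_\infty$. Then $Z_v\in\mathcal H_\infty\cap L^2$, $DZ_v=0$, and $|Z_v|^2=\frac12|v|^2|F_\infty|^2$.

**Lemma 5.2.** *If $2\pi/\tau\ge7/4$, the kernel of $D$ in $\mathcal H_\infty$ is $\{Z_v:v\in\mathbb R^4\}$.*

*Proof.* The operator $D$ commutes with averaging in $t$. So we may treat forms of mean zero and $t$-independent forms separately.

Suppose $a$ has mean zero in $t$. Since $\nabla_t=\partial_t+Hn\times$ and $0\le H<1$, Wirtinger's inequality gives
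$$\int|\nabla_ta|^2dt\ge(\tfrac74-H)^2\int|a|^2dt.$$
The description of the curvature in Section 3, together with $K\le1$, gives
$$|\langle F_\infty,[a\wedge a]\rangle|\le\Big(H'+\frac{2H}{|y|}\Big)|a|^2=(1-H^2)|a|^2 .$$
Since $(\frac74-H)^2-2(1-H^2)\ge\frac1{24}$, equation (5.3) shows that $Da=0$ forces $a=0$.

For $t$-independent $a$, the equation $Da=0$ is the linearised Bogomolny equation with its gauge condition. We use the classical fact that *at the charge one SU(2) monopole on $\mathbb R^3$, the $L^2$ solutions of this system form a real vector space of dimension four* ([We], [T], [AH, Ch. 3]). The $Z_v$ span this space, so it remains to show that $a\in L^2$.

The component of $a$ orthogonal to $n$ is in $L^2$, because $\nabla_ta=Hn\times a$. Let $f=\langle a,n\rangle$, and let $D_{\rm fl}$ be the operator $D$ for the trivial real line bundle. We have $a\in L^6(\mathbb R^3)$ and $|\nabla n|\le CK/|y|\in L^{3/2}$. Hence $|D_{\rm fl}f|\le C|\nabla n||a|\in L^{6/5}$. As $D_{\rm fl}^*D_{\rm fl}$ is the Laplacian and $f\in L^6$, the form $f$ is the convolution of $D_{\rm fl}f$ with a kernel of size $|y|^{-2}$. The Hardy–Littlewood–Sobolev inequality gives $f\in L^2$. ∎

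### Uniform invertibility

Given $\dot{\mathbf p}\in\mathbb R^6$, there is a unique $M_i\in\mathbb R I\oplus\mathfrak{su}(2)$ such that the field $V_i(z)=M_iz$ is normal to $C_i$ and projects to $\dot p_i$ along it. This holds because $M\mapsto Mz$ is an isomorphism onto $\mathbb C^2$ for $z\neq0$, and $M$ commutes with the Hopf action. Each $V_i$ is a conformal vector field on $S^4$.

Let $V_{\rm dil}(z)=z$ be the dilation field, and put
$$V_{\dot{\mathbf p}}=\sum_i\chi(r_i/2r_0)V_i,\qquad \mathcal V=\{V_{\dot{\mathbf p}}:\dot{\mathbf p}\in\mathbb R^6\}\oplus\mathbb RV_{\rm dil}.$$
This is a seven-dimensional space of $G$-invariant vector fields.

Pick one circle from each of the five $G$-orbits. Normalise its coordinates so that its stabiliser contains $(\theta,\psi)\mapsto(-\theta,-\psi)$. The value of $V\in\mathcal V$ at the point $r=\theta=0$ is a vector $v_i$ in $y$-space. It lies in $\mathcal V_i=\operatorname{span}(e_1,e_3)$ for the two polygon orbits, and in $\mathcal V_i=\mathbb Re_3$ for $C_1,C_2,C_3$.

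The map $\mathcal V\to\bigoplus\mathcal V_i$ is injective, since our parameters keep the first polygon on the unit sphere while dilation does not. So it is an isomorphism. We use it to define a norm $|V|$, and then $\|V\|_{C^1}\le C|V|$.

Set
$$Y_V=k^{1/2}\sum_i\chi(\lambda_ir_i)\,\iota_VF_A .$$
By (4.3) and the convergence to $A_\infty$,
$$\|\varrho Y_V\|_{L^2}\le C|V|,\qquad\|Y_V\|_{L^2}\le Ck|V|,\qquad (Y_V,\iota_VF_A)\ge C^{-1}k^{3/2}|V|^2.\tag{5.4}$$

**Proposition 5.3.** *For large $k$ the map*
$$\mathcal H\oplus\mathcal V\to\mathcal H^*\oplus\mathcal V^*,\qquad (a,V)\mapsto\big(\mathcal L(a,\cdot)-(Y_V,\cdot),\ \ V'\mapsto(a,Y_{V'})\big)$$
*is invertible, with uniformly bounded inverse.*

*Proof.* By (5.2) the map is Fredholm of index zero, so a uniform lower bound suffices. Suppose there is a sequence with $k\to\infty$ and $\|a\|+|V|=1$ whose images tend to zero. Pass to a subsequence along which $\mathbf p$, $m/k$ and the $v_i$ converge.

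Fix one of the five circles. Let $\tilde a$ be $k^{1/2}$ times the pullback of $a$ to the coordinates $(y,t)$. After multiplication by constants, the round metric converges to the flat metric in these coordinates. The integrals of $|\nabla a|^2$ and $|a|^2/\varrho^2$ are scale invariant, and each of the $k$ sectors of the tube carries the same share of them. So $\nabla\tilde a$ and $\tilde a/|y|$ are bounded in $L^2$ on one sector.

Along a subsequence, $\tilde a\to a_\infty$ weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. The generator of $\mathbb Z_k$ shifts $t$ by $\pm2\pi\lambda_i/k$, and it rotates $y$ and the fibre through $\pm2\pi/k$. Hence $a_\infty\in\mathcal H_\infty$ on $M_\tau$, where $2\pi/\tau=\lim k/\lambda_i\ge7/4$ by (2.1).

Take a smooth compactly supported form $b$ in the variables $(y,t)$. Transplant it to the tube, sum over $G$, and multiply by $k^{-1/2}$. The translates have bounded overlap, so this gives a bounded sequence in $\mathcal H$. Testing with it and passing to the limit yields
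$$(Da_\infty,Db)=c_i\,(\chi(|y|)Z_{v_i},b)$$
for a constant $c_i>0$. By density this holds on $M_\tau$ for all $b\in\mathcal H_\infty$. Taking $b=Z_{v_i}$ gives $v_i=0$. Taking $b=a_\infty$ and using Lemma 5.2 then gives $a_\infty=Z_w$ for some $w\in\mathbb R^4$.

The limit is invariant under $(y_1,y_2,y_3,t)\mapsto(y_1,-y_2,y_3,-t)$. For $C_1,C_2,C_3$ it is also invariant under a rotation through $2\pi/N$ about $e_3$, composed with a translation in $t$. Hence $w\in\mathcal V_i$.

Choose $V'$ with value $w$ at this circle and $0$ at the other four. The condition $(a,Y_{V'})\to0$ becomes $(Z_w,\chi(|y|) Z_w)=0$, so $w=0$.

We have shown that $|V|\to0$, and that $\int_{\varrho\le R/k}|F_A||a|^2\to0$ for every fixed $R$. On the remaining region we use $|[a\wedge a]|\le C|a^\perp||a|$. For $R\ge R_0$, estimates (4.3) and (5.1) and Lemma 5.1 give
$$\int_{\varrho\ge R/k}|F_A|\,|[a\wedge a]|\le\frac{Ck}R\,\|a^\perp\|_{L^2(\varrho\ge R/k)}\,\|a/\varrho\|_{L^2}\le\frac CR .$$
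Since $\mathcal L(a,a)\to0$, equation (5.2) implies $\limsup\|a\|^2\le C/R$ for all large $R$. This contradicts $\|a\|+|V|=1$. ∎

## 6. Proof of the Theorem

### Step 1. The projected equation

We seek $(a,V)\in\mathcal H\oplus\mathcal V$ such that $B=A+a$ satisfies
$$J_B+d_Bd_A^*a=Y_V,\qquad (a,Y_{V'})=0\quad\text{for all }V'\in\mathcal V.\tag{6.1}$$
The weak form of the first equation is
$$\mathcal L(a,\cdot)-(Y_V,\cdot)=-(J_A,\cdot)-\mathcal Q(a),$$
where $\mathcal Q(a)$ has the form $a*\nabla_Aa+a*a*a$ with universal coefficients. By (5.1),
$$\|\mathcal Q(a)-\mathcal Q(a')\|_{\mathcal H^*}\le C(\|a\|+\|a'\|)\|a-a'\|$$
on the unit ball. Also $\|J_A\|_{\mathcal H^*}\le C\delta$ by (4.3).

Proposition 5.3 and the contraction principle give a solution with
$$\|a\|+|V|\le C\delta,\qquad\text{hence}\qquad \|F_B-F_A\|_{L^2}\le C\delta.\tag{6.2}$$
It is unique in a ball of fixed radius. By the implicit function theorem it depends continuously on $\mathbf p$. By $G$-invariance, the weak equation holds against all test forms.

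The solution is smooth, by the following standard argument. We have
$$(\nabla_A^*\nabla_A+1)a-a*\nabla_Aa-a*a*a\in L^2.$$
Write $a=a'+a''$ with $a'$ smooth and $\|a''\|_{L^4}$ as small as we like. The operator
$$u\mapsto(\nabla_A^*\nabla_A+1)u-a''*\nabla_Au-a''*a''*u$$
is then invertible from $W^{1,p}$ to $W^{-1,p}$ for both $p=2$ and $p=3$. It sends $a$ into $L^2\subset W^{-1,3}$. Thus $a\in W^{1,3}$, and elliptic bootstrapping applies.

### Step 2. The force

The stress-energy tensor of $B$ is
$$T_B(u,v)=\langle\iota_uF_B,\iota_vF_B\rangle-\tfrac12|F_B|^2\langle u,v\rangle.$$
It is symmetric and trace-free. For any vector field $V'$, the Bianchi identity gives
$$\Theta(V'):=(J_B,\iota_{V'}F_B)=\int\langle T_B,\nabla V'\rangle .$$
The last integrand vanishes wherever $V'$ is conformal. In particular $\Theta(V_{\rm dil})=0$. We claim that
$$\Theta(V_{\dot{\mathbf p}})=32\pi^2\,dW(\dot{\mathbf p})+O(\delta|\dot{\mathbf p}|).\tag{6.3}$$

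Only the shells $2r_0\le r_i\le4r_0$ contribute, and there $F_A=n\mathcal F$ is bounded. By (6.2), we may replace $T_B$ by the stress-energy tensor $T$ of $\mathcal F$ at a cost $O(\delta|\dot{\mathbf p}|)$.

The resulting integrals are conformally invariant, so we use the metric of $H^3\times S^1$. The field $T(\cdot,V_i)$ is divergence-free on $U_i\setminus C_i$. So the $i$-th shell contributes
$$-\lim_{r\to0}\int_{\{r_i=r\}}T(\partial_r,V_i).$$

Let $\mathcal G=\sum_{\varepsilon_j=-\varepsilon_i}\Omega_j$, which is smooth on $U_i$. For any real 2-form $F$ one has $T(u,v)=2\langle\iota_uF^+,\iota_vF^-\rangle$, and this expression is symmetric in $u,v$. Since $\iota_{\partial_r}\Omega_i=d\theta/\sinh^2r$,
$$T(\partial_r,V_i)=\frac{2\,\mathcal G(V_i,\partial_\theta)}{\sinh^2r}+O(1).$$
On $C_i$ we have $\partial_\theta=q_iX$. So (3.2) gives there
$$\mathcal G(V_i,\partial_\theta)=-2q_i\sum_{\varepsilon_j=-\varepsilon_i}q_j\,du_j(\dot p_i).$$
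The hypersurface $\{r_i=r\}$ has volume $8\pi^2\sinh^2r$. Summing over $i$ and using (3.3) proves (6.3).

By Lemma 2.1 and (6.3), for every large $k$ and every $m$ satisfying (2.1), there is $\mathbf p\in\mathcal U$ at which $\Theta(V_{\dot{\mathbf p}})=0$ for all $\dot{\mathbf p}$. Fix this $\mathbf p$. Then $\Theta$ vanishes on all of $\mathcal V$.

### Step 3. The multipliers vanish

Put $\varphi=d_A^*a$, so that $J_B+d_B\varphi=Y_V$. Since $d_B^*J_B=0$, the two terms on the left are orthogonal. By (5.4),
$$\|J_B\|_{L^2}+\|d_B\varphi\|_{L^2}\le Ck|V|.\tag{6.4}$$
Lemma 5.1 and the smallness of $\|a\|_{L^4}$ give $\|\varphi\|_{L^4}\le C\|d_B\varphi\|_{L^2}\le Ck|V|$. Also, since $\delta k^{1/2}\le1$,
$$\|d_B^*\iota_VF_A\|_{L^{4/3}}\le C|V|\big(\|F_A\|_{L^{4/3}}+\|J_A\|_{L^{4/3}}+\|a\|_{L^4}\|F_A\|_{L^2}\big)\le C|V| .$$
Using (5.4), (6.2) and $\Theta(V)=0$, we obtain
$$C^{-1}k^{3/2}|V|^2\le(Y_V,\iota_VF_A)=\big(J_B,\iota_V(F_A-F_B)\big)+(\varphi,d_B^*\iota_VF_A)\le Ck|V|^2 .$$
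For large $k$ this forces $V=0$. By (6.4), $J_B=0$.

So for every pair $(m,k)$ satisfying (2.1) there is a smooth Yang–Mills connection $B$. By (4.4) and (6.2),
$$\kappa(B)=(2N-1)m-(N-1)k+\kappa_0,\qquad \mathcal E(B)=m+(N+1)k+O(1).\tag{6.5}$$

### Step 4. Prescribing the charge

Let $\kappa\in\mathbb Z$ and write $m=2+Nl$. The equation $\kappa(B)=\kappa$ reads
$$N(2N-1)\,l-(N-1)\,k=\kappa-\kappa_0-2(2N-1).$$
The two coefficients are coprime, because $N(2N-1)\equiv1\pmod{N-1}$. So the solutions $(m,k)$ form an arithmetic progression with step $\big(N(N-1),\,N(2N-1)\big)$. Along it,
$$\frac mk=\frac{N-1}{2N-1}+O\Big(\frac{1+|\kappa|}k\Big).$$
Since $N\ge5$, we have $\frac37<\frac{N-1}{2N-1}<\frac12$. Hence (2.1) holds for all members of the progression with $k\ge C(1+|\kappa|)$.

By (6.5), the corresponding energies lie within a uniformly bounded distance of an increasing arithmetic progression. Its step is independent of $\kappa$, and its first term is $O(1+|\kappa|)$. So for a suitable $C_0>1$, every interval $[\Lambda,\Lambda+C_0]$ with $\Lambda\ge C_0(1+|\kappa|)$ contains one of these energies.

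Such a solution has $\mathcal E(B)>|\kappa|$, so it is not an instanton. It is irreducible, because the curvature of a reducible Yang–Mills connection on $S^4$ is a harmonic 2-form and therefore vanishes. ∎
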